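\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\e{\varepsilon}
\def\ind{\mathbf{1}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Heavy-tailed polymers at intermediate disorder]{The phase diagram of heavy-tailed directed polymers in the intermediate disorder regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fluctuation exponents of a non-solvable $1+1$ dimensional directed polymer in a Poisson environment, at inverse temperature $n^{-\alpha}$ and with weights of tail index $\mu$, for every $\mu>2$ and every $\alpha\ge0$ below the diffusive threshold. The phase diagram conjectured by Dey and Zygouras is correct for $\mu\le5$ and for $\mu\ge6$. For $5<\mu<6$ and $\alpha>0$ it fails: there is a third phase, with free energy exponent $(3-2\alpha\mu)/9$. Near the diffusive threshold we obtain the same exponents for the standard lattice polymer, which disproves the conjecture in its original setting.
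\end{abstract}

\maketitle

\section{Main results}

\subsection{Introduction}

A {\sl directed polymer} is a random walk reweighted by the random potential that it meets. In the usual $1+1$ dimensional formulation $(\mathsf S_t)$ is simple symmetric random walk on $\bZ$ with law $P$, the weights $\omega(t,x)$ are i.i.d.\ with law $\P$, and the partition function and polymer measure are
\be\label{lattice}
\mathcal Z_n=E\bigl[e^{\beta\sum_{t=1}^n\omega(t,\mathsf S_t)}\bigr],\qquad
d\mathcal Q_n=\mathcal Z_n^{-1}e^{\beta\sum_{t=1}^n\omega(t,\mathsf S_t)}\,dP .
\ee
One expects $\log\mathcal Z_n$ to fluctuate on a scale $n^\chi$ and the path on a scale $n^\zeta$, with $\chi=2\zeta-1$.

In the {\sl intermediate disorder regime} $\beta=\beta_0n^{-\alpha}$. For light-tailed weights Alberts, Khanin and Quastel \cite{AKQ} predicted $\chi=\frac13(1-4\alpha)$ for $0\le\alpha\le\frac14$. Moreno Flores, Sepp\"al\"ainen and Valk\'o \cite{MSV} proved this for the exactly solvable O'Connell--Yor polymer. Krishnan and Quastel \cite{KQ} treated the log-gamma polymer and its perturbations. By comparison with that model, Ransford \cite{Ran} reached general light-tailed weights for $\alpha>\frac15$.

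How universal are these exponents? Suppose that
\be\label{tail}
\P(\omega>r)=r^{-\mu+o(1)}\qquad\text{as }r\to\infty .
\ee
At fixed temperature a Flory argument predicts that the Kardar--Parisi--Zhang (KPZ) value $\frac13$ gives way to $3/(2\mu-1)$ when $2<\mu<5$ \cite{BBP,GLBR}. Dey and Zygouras \cite{DZ} combined the two predictions into a phase diagram. For $\mu>2$ its superdiffusive part reads
\be\label{DZ}
\chi_{\rm DZ}=\max\Bigl\{\frac{1-4\alpha}3,\ \frac{3-2\alpha\mu}{2\mu-1}\Bigr\},\qquad
\zeta_{\rm DZ}=\frac{1+\chi_{\rm DZ}}2,\qquad
0\le\alpha<\alpha_c=\frac3{2(\mu\wedge6)} .
\ee
They established the diffusive part $\alpha\ge\alpha_c$. The case $\mu<2$ was settled by Berger and Torri \cite{BT}, following \cite{AL,HM}. For $\mu=2$ at zero temperature see \cite{BSV,GGN}. We know of no published result that identifies the exponents at a point with $2<\mu<6$ and $\alpha<\alpha_c$.

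We find that the exponents are instead
\be\label{exp}
\chi=\frac{3-2\alpha(\mu\wedge6)}{2(\mu\wedge5)-1},\qquad \zeta=\frac{1+\chi}2 .
\ee
Our results are the following.
\begin{enumerate}
\item[(i)] For a polymer with Gaussian steps in a Poisson environment, \eqref{exp} holds for all $\mu>2$ and $0\le\alpha<\alpha_c$.
\item[(ii)] This confirms \eqref{DZ} for $\mu\le5$ and for $\mu\ge6$. For $5<\mu<6$ and $\alpha>0$ the exponent $(3-2\alpha\mu)/9$ is strictly larger than both candidates in \eqref{DZ}. In particular, when $\alpha>0$ the exponents of \cite{AKQ,MSV} hold if and only if $\mu\ge6$.
\item[(iii)] For the lattice model \eqref{lattice}, \eqref{exp} holds when $2<\mu<6$ and $\alpha$ is close to $\alpha_c$. So \eqref{DZ} is false for the model for which it was proposed.
\end{enumerate}

The third phase has a simple explanation. Disorder first matters at a time $t_*$. For $\mu>6$ this time is $\beta^{-4}$ and is set by the variance of the weights. For $\mu<6$ it is $\beta^{-2\mu/3}$, the time at which a weight of size $1/\beta$ first comes within diffusive reach. Beyond $t_*$ the fluctuations grow like a power of $n/t_*$, and this power changes at $\mu=5$. Thus for $5<\mu<6$ rare weights set the unit of time, but they then act collectively and produce the KPZ power $\frac13$.

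The coupling method of \cite{MSV} needs an explicit stationary model, and none is known here. Our main tool is a renormalization inequality, Proposition \ref{core}: if the weights and the fluctuations up to time $t$ are at most $S$, then the fluctuations at time $kt$ are at most $k^{1/3}S$, up to subpolynomial factors. Both this inequality and the lower bound for $\mu>5$ rest on an identity which expresses a covariance of two polymers through a positive measure located where they merge.

Several ingredients have earlier sources. The identity is a Poisson counterpart of the Gaussian integration by parts of Gu and Quastel \cite{GQ}, who also use the exchangeability of two paths after they meet. Shear invariance is used as in \cite{BL}. Conditioning on a path and applying the FKG inequality off it, and the high cost of thin tubes, are ideas from last passage percolation \cite{BHS,BSS}. Estimate \eqref{volume} is an averaged form of Alexandrov's estimate for convex functions.

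We do not obtain limit distributions or bounds up to constants. For the lattice model with $\alpha$ far from $\alpha_c$, formula \eqref{exp} remains a conjecture.

\vspace{2ex}
\noindent\textsc{Organization of the paper.} Sections \ref{s-poi} and \ref{s-lat} state the two theorems, which are proved in Sections \ref{pf-poi} and \ref{pf-lat}. Section \ref{facts} records three standard facts about Poisson processes.

\vspace{2ex}
\noindent\textsc{Notation and conventions.} The heat kernel is $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. Rounding of times to integers is suppressed. Constants $c,C$ may change from line to line.

Everything may depend on $n$, which is large. A number is {\sl polynomial} if it is $O(n^C)$ for some $C$, and {\sl negligible} if it is $O(n^{-C})$ for every $C$. An event holds {\sl with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write
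\[
Y\prec S\quad\text{if}\quad \|Y\|_p\le n^\e S\ \text{ for all $p<\infty$, $\e>0$ and $n\ge n_0(p,\e)$},
\]
uniformly in any further parameters. This relation survives a maximum over polynomially many variables, and it implies $|Y|\le n^\e S$ w.o.p. We call $Y$ {\sl tame} if $Y\prec n^C$ for some $C$. A tame variable has a negligible integral over an event of negligible probability.

\subsection{The polymer in a Poisson environment}\label{s-poi}

For each $t\in\bZ$, independently, let $\{x_{t,i}\}$ be a rate one Poisson process on $\bR$ with i.i.d.\ positive marks $\omega_{t,i}$ that satisfy \eqref{tail}. Put
\[
\xi_t(dx)=dx+\sum_i(e^{\beta\omega_{t,i}}-1)\,\delta_{x_{t,i}}(dx).
\]
A unit interval with potential $\omega$ would carry the excess mass $e^{\beta\omega}-1$. Here this mass sits at one point. The partition function between $(s,x)$ and $(t,y)$ is
\[
Z(s,x;t,y)=\int\prod_{r=s+1}^tp_1(X_r-X_{r-1})\prod_{r=s+1}^{t-1}\xi_r(dX_r),\qquad X_s=x,\ X_t=y .
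\]
This is a discrete-time version of the polymer in L\'evy noise of \cite{BLa}. The {\sl point-to-point} model has $Z_n=Z(0,0;n,0)$, and the {\sl point-to-line} model has $Z_n=\int Z(0,0;n,y)\,dy$. In either case $Q_n$ is the corresponding probability measure on paths $X$.

\begin{theorem}\label{main}
Let $\mu>2$, $\beta_0>0$, $0\le\alpha<\alpha_c$ and $\beta=\beta_0n^{-\alpha}$. Define $\chi,\zeta$ by \eqref{exp}. For both models and every $\gamma\in(0,1)$,
\[
\E\,|\log Z_n-\E\log Z_n|=n^{\chi+o(1)},\qquad \E E^{Q_n}|X_{\gamma n}|=n^{\zeta+o(1)} .
\]
For the point-to-line model $\gamma=1$ is also allowed.
\end{theorem}

\subsection{The lattice polymer}\label{s-lat}

\begin{theorem}\label{main2}
For each $\mu\in(2,6)$ there is $\alpha_\mu<\alpha_c$ with the following property. Let the weights in \eqref{lattice} have finite variance and satisfy \eqref{tail}. Let $\beta=\beta_0n^{-\alpha}$ with $\beta_0>0$ and $\alpha_\mu<\alpha<\alpha_c$, and define $\chi,\zeta$ by \eqref{exp}. There are constants $c_n$ such that for every $\e>0$
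\[
\P\bigl(|\log\mathcal Z_n-c_n|>n^{\chi+\e}\bigr)\to0,\qquad \E\mathcal Q_n\bigl(|\mathsf S_n|>n^{\zeta+\e}\bigr)\to0,
\]
while for large $n$
\[
\inf_{c\in\bR}\P\bigl(|\log\mathcal Z_n-c|>n^{\chi-\e}\bigr)\ge n^{-\e},\qquad
\E\mathcal Q_n\bigl(|\mathsf S_n|>n^{\zeta-\e}\bigr)\ge n^{-\e}.
\]
\end{theorem}

In \cite{DZ} the path exponent is defined by the growth of $\E E^{\mathcal Q_n}|\mathsf S_n|$. By the theorem this is at least $n^{\zeta-o(1)}$, and $\zeta>\zeta_{\rm DZ}$ when $5<\mu<6$.

\section{Proofs for the Poisson polymer}\label{pf-poi}

The environment is a Poisson process $\eta$ of {\sl atoms} $(t,x,w)$, with intensity $dx\,\lambda(dw)$ in each {\sl layer} $t$. An atom has {\sl weight} $w>0$ and contributes the mass $u=e^w-1$ to $\xi_t$. In Theorem \ref{main}, $\lambda$ is the law of $\beta\omega$. We prove the theorem for any $\lambda=\lambda_n$ of total mass at most $1$ with the following two properties. First, for every $\e>0$ and large $n$,
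\be\label{H1}
(nr)^{-\e}\le(n^\alpha r)^\mu\lambda(r,\infty)\le(nr)^\e\qquad\text{for }r\ge1,
\ee
and the upper bound also holds for $r\ge n^{-\alpha/4}$. Second,
\be\label{H2}
\int_0^1w^2\lambda(dw)\le Cn^{-2\alpha},\quad\text{with a matching lower bound if $\mu>6$ and $\alpha>0$.}
\ee

\subsection{Preliminaries}\label{s-pre}

In Sections \ref{s-pre}--\ref{s-core} we do not use \eqref{H1}--\eqref{H2}. We assume instead that all weights are at most $M$, where $M\ge1$ is polynomial. All times are polynomial. Put
\[
A(s,x;t,y)=\log\frac{Z(s,x;t,y)}{p_{t-s}(y-x)}\ge0,\qquad A_t=A(0,0;t,0),\qquad a(t)=\E A_t .
\]
The function $A(s,x;t,y)+x^2+y^2$ is convex in $(x,y)$. Hence for any $c$ and any unit square $\square$,
\be\label{grid}
\sup_\square|A-c|\le C+C\max\{|A-c|\text{ at integer points within distance $3$ of }\square\}.
\ee

Consider a polymer on $[0,t]$, with both ends pinned or one end free. Let $F$ be the logarithm of its partition function and $Q$ its path measure. For $z=(r,x)$ let $\rho(z)$ be the product of the partition functions up to $z$ and from $z$, divided by $e^F$. Then $\rho(r,\cdot)$ is the density of $X_r$ with respect to $\xi_r$. Let $Q^z$ be $Q$ conditioned on $X_r=x$. Since $\log\rho(r,x)+x^2$ is convex and $\int\rho\,dx\le1$, comparison with a tangent line gives
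\be\label{rho1}
\rho\le\pi^{-1/2}\le1 .
\ee
Adding an atom at $z$ multiplies $e^F$ by $1+u\rho(z)\le e^w$.

For $h:\bZ\to\bR$, the {\sl sheared} environment $\eta^h$ is obtained by translating layer $r$ by $-h_r$. It has the law of $\eta$. Linear $h$ show that $A(s,x;t,y)$ is stationary in $(x,y)\in\bR^2$. Put
\[
\la h,X\ra=\sum_{r=1}^t(h_r-h_{r-1})(X_r-X_{r-1}),\qquad\|h\|^2=\la h,h\ra .
\]
If $h$ vanishes at the pinned ends, a change of variables gives
\be\label{shear}
F(\eta^h)-F(\eta)+\tfrac12\|h\|^2=\log E^Qe^{\la h,X\ra}\ \ge\ \log\rho(z)+\log E^{Q^z}e^{\la h,X\ra}.
\ee
The inequality is \eqref{rho1} in the environment $\eta^h$. The left side is convex in $h$.

For polynomial $t,S\ge1$ we say that {\sl $\R(t,S)$ holds} if
\[
M\prec S\qquad\text{and}\qquad A_s-a(s)\prec S\ \text{ for all }s\le t+1 .
\]
Since $\E e^{A_s}\le e^{Ms}$, property $\R(t,Mt)$ always holds.

\begin{lemma}\label{basic}
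Assume $\R(t,S)$ and let $s\le t+1$.
\begin{enumerate}
\item[(a)] We have $\sup_{|x|,|y|\le n^C}|A(0,x;s,y)-a(s)|\prec S$ and $\log\int Z(0,0;s,y)\,dy-a(s)\prec S$.
\item[(b)] For the polymer from $(0,0)$ to $(s,0)$ or to the line, there is $\Lambda\prec S$ such that for all $r$ and $x$
\[
\rho(r,x)\le e^{\Lambda-x^2/12r},\qquad Q(|X_r|\ge|x|)\le2e^{\Lambda-x^2/12r}.
\]
\item[(c)] For polymers of length $s$, let $\rho_0$ be the value of $\rho$ when there are no atoms. The supremum of $|\log(\rho/\rho_0)|$ over endpoints and positions in $[-n^C,n^C]$ is $\prec S$.
\item[(d)] Let $\eta'$ have the law of $\eta$ and agree with it outside $t$ given consecutive layers. Then $F(\eta)-F(\eta')\prec S$ for polymers of any polynomial size.
\item[(e)] $\R(kt,\sqrt k\,S)$ holds for polynomial $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $\e>0$. By \eqref{grid} and a sum of $p$th moments over $\bZ^2$ with $p>2/\e$,
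\be\label{Xi}
\sup_{x,y}\,(1+|x|+|y|)^{-\e}\,|A(0,x;s,y)-a(s)|\prec S .
\ee
Both claims follow, the second by integration against $p_s(y)$.

(b) Choose $h$ with $\la h,X\ra=X_r$. Then $\|h\|^2\le r$. Let $\Lambda-S$ be the supremum of $(F(\eta^{vh})-F(\eta)-v^2r/4)_+$ over $r$ and over $v=\pm2^j\sqrt{S/r}$, $j\ge0$. A sum of moments over $j$ gives $\Lambda\prec S$. By \eqref{shear} and convexity, $\log E^Qe^{vX_r}\le\Lambda+3v^2r$ for all real $v$. Take $v=x/6r$ and use Chernoff's bound and the inequality in \eqref{shear}. In particular, $E^Q\max_r|X_r|^2$ is always tame.

(c) By (a) it suffices to show that $a(s)-a(r)-a(s-r)\prec S$. The lower bound follows from \eqref{rho1}. For the upper bound, (b) gives $\int_{|x|\le n^C}\rho\,d\xi_r\ge\frac12$ w.o.p. Combine this with (a) and
\be\label{mass}
\log\xi_r[-n^C,n^C]\prec M .
\ee

(d) Let $r,r'$ be the times just before and just after these layers. By Jensen's inequality, $F(\eta)-F(\eta')$ is at most the $Q$-mean of the difference of the two values of $A(r,X_r;r',X_{r'})$. Apply \eqref{Xi}, and then exchange $\eta$ and $\eta'$.

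(e) Reveal the layers in groups of $t$. The martingale differences are $\prec S$ by (d). Apply Burkholder's inequality.
\end{proof}

For other endpoints (b) holds with $x$ measured from the chord, by a linear shear.

\subsection{A covariance identity}\label{s-cov}

Let $d>0$. We consider two polymers that end at $(N,0)$. They form either the {\sl pinned pair} or the {\sl free pair}:
\begin{align*}
F&=\log Z(0,0;N,0), & G&=\log Z(0,d;N,0),\qquad\text{or}\\
F&=\log\textstyle\int Z(0,x;N,0)\,dx, & G&=\log\textstyle\int e^{xd/N}Z(0,x;N,0)\,dx .
\end{align*}
In both cases $G$ is, up to a constant, $F$ in a linearly sheared environment. Write $Q_F$, $\rho_F$ and $\bar X_F=E^{Q_F}X$ for the objects attached to $F$, and similarly for $G$.

The function $\phi_t(x)=\log(\rho_G/\rho_F)(t,x)$ is nondecreasing, because the Gaussian kernel preserves monotone likelihood ratios. Its derivative is
\be\label{phi}
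\phi_t'(x)=E^{Q_G^z}X_{t-1}-E^{Q_F^z}X_{t-1},\qquad z=(t,x).
\ee
It depends only on the layers before $t$. It is stationary in $x$ and tame, with mean $d/t$ for the pinned pair and $d/N$ for the free pair. Define
\[
\kappa(a,b)=\int\lambda(dw)\int_0^{e^w-1}\frac{v\,ab\,dv}{(1+va)(1+vb)},\qquad
\Phi_t=\int\kappa\bigl(\rho_F(t,x),\rho_G(t,x)\bigr)\,\phi_t'(x)\,dx\ge0 .
\]
For $a,b\le1$ we have
\be\label{kappa}
\kappa(a,b)\le\min\{M,\,e^Ma,\,e^Mb\}.
\ee
So by Lemma \ref{basic}(b), $\Phi_t$ is tame, and the region $|x|>n^C$ contributes negligibly to its mean when $C$ is large.

\begin{lemma}\label{cov}
Let $h$ vanish at the pinned ends and on all layers of $(0,N)$ outside a set $I$. Let $\E_I$ integrate out the layers in $I$. Then
\[
\E_I\la h,\bar X_F\ra=\E_I\bigl[F\la h,\bar X_F\ra\bigr]=0,\qquad
\E_I\bigl[G\la h,\bar X_F\ra\bigr]=\sum_{t=1}^{N-1}h_t\,\E_I\Phi_t .
\]
If $h_0=0$, the first two identities also hold with $G$ in place of $F$.
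\end{lemma}

\begin{proof}
Differentiation of the heat kernels gives
\[
\int\partial_x\rho_F(t,x)\,\xi_t(dx)=E^{Q_F}[X_{t+1}-2X_t+X_{t-1}].
\]
It also shows that $\int|\partial_x\rho_F|\,d\xi_t$ is tame, which justifies the exchanges of integrals below. The Lebesgue part of $\xi_t$ contributes zero. At a free start $E^{Q_F}[X_1-X_0]=0$. Summation by parts therefore yields
\[
\la h,\bar X_F\ra=-\sum_{(t,x,w)\in\eta,\ 0<t<N}h_t\,u\,\partial_x\rho_F(t,x).
\]
Put $L_F=\log(1+u\rho_F(t,x))$ and define $L_G$ likewise. Adding the atom $(t,x,w)$ turns $u\,\partial_x\rho_F$ into $\partial_xL_F$ and $G$ into $G+L_G$. By Mecke's formula \eqref{mecke} and $\int\partial_xL_F\,dx=0$,
\[
\E_I\bigl[G\la h,\bar X_F\ra\bigr]=-\sum_th_t\,\E_I\int\lambda(dw)\int L_G\,\partial_xL_F\,dx .
\]
The inner integral vanishes at $u=0$. After an integration by parts, its derivative in $u$ is
\[
\int(\partial_uL_G\,\partial_xL_F-\partial_xL_G\,\partial_uL_F)\,dx
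=-\int\frac{u\rho_F\rho_G}{(1+u\rho_F)(1+u\rho_G)}\,\phi_t'\,dx .
\]
This proves the last identity. The others follow on replacing $G$ by $1$ or by $F$. The same computation applies to the second polymer when $h_0=0$.
\end{proof}

\subsection{Growth of fluctuations across scales}\label{s-core}

\begin{proposition}\label{core}
If $\R(t,S)$ holds, then $\R(kt,k^{1/3}S)$ holds for every polynomial $k\ge1$.
\end{proposition}

The proof is by contradiction and fills this section. We first find a range of scales on which the fluctuations follow a power law with exponent $\theta>\frac13$. We then show that $\sum_t\Phi_t$ comes from very few short time intervals. By Lemma \ref{cov} the free energy then has at most diffusive increments in space, and this forces $\theta\le\frac13$.

Suppose that the proposition fails. Pass to a subsequence along which it fails for fixed $p$ and $\e$, along which the logarithms of $t,k,S$ to base $n$ converge, and along which all the limits in
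\[
\psi(b)=\sup_{p\in\mathbb N}\ \lim_n\ \log_n\Bigl(M+\max_{s\le n^b+1}\|A_s-a(s)\|_p\Bigr),\qquad b\in\mathbb Q_+,
\]
exist. Along any further subsequence, $\R(n^b,n^c)$ holds if and only if $c\ge\psi(b)$. The function $\psi$ is nondecreasing, and it is $\frac12$-Lipschitz by Lemma \ref{basic}(e). So it extends to real $b$ with the same property, and factors $n^{o(1)}$ play no role. By assumption $\psi$ has a chord of slope greater than $\frac13$. Hence there is $b>0$ at which $\theta=\psi'(b)$ exists and lies in $(\frac13,\frac12]$.

We now free the letters $t,k,\e$ for other use. Fix an integer $J$ with
\be\label{J}
J(3\theta-1)>64 .
\ee
Then choose $\e>0$ small in terms of $J$, and finally $\delta>0$ small. Put
\begin{gather*}
\tau=n^b,\qquad k=2\lceil n^\delta\rceil,\qquad K=k^J,\qquad N=K\tau,\\
W=K^{2\e}n^{\psi(b)},\qquad\sigma(t)=W(t/\tau)^\theta,\qquad\ell(t)=\sqrt{t\sigma(t)} .
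\end{gather*}
For small $\delta$ we have $K^{10}\le\tau$. By differentiability at $b$ we also have, for $\tau/K\le t\le KN$,
\be\label{power}
\R(t,K^{-\e}\sigma(t))\text{ holds, and }\R(t,K^{-3\e}\sigma(t))\text{ fails along every subsequence.}
\ee
In particular $M\le K^{-1/3}W$. The constant $C$ in powers $K^{C\e}$ below is absolute, and $\e$ is so small that $K^{C\e}\le k^{1/10}$.

\begin{lemma}\label{modulus}
For $\tau\le t\le N$ and $2\le q\le K$,
\[
\sup_{|x|,|y|\le\ell(t)/q}|A(0,x;t,y)-A_t|\prec q^{-1/3}\sigma(t).
\]
\end{lemma}

\begin{proof}
By \eqref{grid}, stationarity and time reversal, it is enough to treat $x=0$ and a single $|y|\le2\ell(t)/q$. We have $A(0,0;t,y)=A_t(\eta^g)$ with $g_r=yr/t$. Let $h$ follow $g$ until time $t-t/q$ and then return linearly to $0$ at time $t$. By Lemma \ref{basic}(d),
\[
A_t(\eta^g)-A_t(\eta^h)\prec\sigma(t/q)\le q^{-1/3}\sigma(t).
\]
Also $\|h\|^2\le C\sigma(t)/q$. The convex function $f(v)=A_t(\eta^{vh})-A_t+v^2\|h\|^2/2$ satisfies $f(0)=0$ and $f(\pm\sqrt q)\prec\sigma(t)$. Hence $f(1)\prec q^{-1/2}\sigma(t)$.
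\end{proof}

\begin{lemma}\label{nondeg}
For $\tau\le t\le N$,
\[
\E|A(0,2\ell(t);t,0)-A_t|\ge K^{-C\e}\sigma(t)\qquad\text{and}\qquad a(2t)-2a(t)\ge K^{-C\e}\sigma(t).
\]
\end{lemma}

\begin{proof}
Write $\sigma=\sigma(t)$, $\ell=\ell(t)$ and $q=K^{9\e}$. We first show that
\be\label{first}
\E|A_t-a(t)|\ge q^{-9}\sigma .
\ee
Suppose this fails along a subsequence. Let $U$ be the supremum of $|A(0,x;t,y)-a(t)|$ over $|x|,|y|\le q\ell$. Then $U\prec\sigma$. Cover the range by $Cq^8$ squares of side $\ell/q^3$. Lemma \ref{modulus} gives $\E U\prec\sigma/q$. By Rosenthal's inequality a sum of $\lceil q\rceil$ independent copies of $U$ has $L^p$ norm at most $C_p(q\E U+q^{1/p}\|U\|_p)$. As $p$ is arbitrary, this sum is $\prec\sigma$.

For $s\le qt+1$, cut $[0,s]$ into intervals of length $t$ and a shorter remainder. By Lemma \ref{basic}(b), w.o.p.\ the polymer lies in $[-q\ell,q\ell]$ at all cutting times with quenched probability at least $\frac12$. So does the Gaussian bridge. At the cutting times use \eqref{mass} for an upper bound and $\xi\ge dx$ for a lower bound. Since $qM\le\sigma$, it follows that $A_s$ differs from a constant by a term $\prec\sigma$. Thus $\R(qt,\sigma)$ holds along the subsequence. But $\sigma\le K^{-3\e}\sigma(qt)$, which contradicts \eqref{power}. This proves \eqref{first}.

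By Lemma \ref{basic}(b), deleting the atoms with $|x|\ge\ell$ changes $A_t$ by at most $\log2$ w.o.p. So $A_t$ and $A(0,2\ell;t,2\ell)$ are within $O(1)$ in $L^1$ of two independent copies of one variable. Move the two endpoints one at a time. The first claim now follows from \eqref{first} and time reversal.

For an integer $m\ge1$ and $y=2\ell/m$, the triangle inequality gives
\[
\E|A(0,0;t,y)-A_t|\ge K^{-C\e}\sigma/m .
\]
By \eqref{rho1}, $Z(0,0;2t,0)\ge Z(0,0;t,x)Z(t,x;2t,0)$ for every $x$. Choose $x\in\{0,y\}$ to maximize $A(0,0;t,x)$. This choice is independent of the layers after $t$, so
\[
a(2t)-2a(t)\ge K^{-C\e}\sigma/(2m)-4\sigma/m^2-C\log n .
\]
Take $m=\lceil16K^{C\e}\rceil$ and recall that $\sigma\ge K^{1/3}$.
\end{proof}

Put $T_j=k^j\tau$ and $R_j=\ell(T_{j-1})/k$. The next lemma says that two paths which stay close must share an atom.

\begin{lemma}\label{tube}
Let $1\le j\le J$. Sample $X$ and $X'$ independently, in the same environment, from two polymers with deterministic polynomial endpoints whose time intervals contain $[s,s+T_j]$. Consider the event that they share no atom and that $|X_r-X_r'|\le R_j$ for $r=s+iT_{j-1}$, $0\le i\le k$. Its annealed probability is negligible.
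\end{lemma}

\begin{proof}
Write $t=T_{j-1}$ and $\sigma=\sigma(t)$. Let $\eta^-$ be $\eta$ without the atoms used by $X$. Condition on $X$ and on these atoms. By Mecke's formula, the law of $\eta^-$ is the Poisson law tilted by the reciprocal of the partition function of $X$. This density is decreasing. By \eqref{fkg}, increasing events are at most as likely for $\eta^-$ as for a fresh environment.

For $1\le i\le k$ let $U_i$ be the supremum of $A$ across the $i$th interval of length $t$, computed in $\eta^-$, over endpoints within $R_j$ of $X$. In a fresh environment the $U_i$ are i.i.d., and $U_i-a(t)\prec\sigma$. Moreover $\E U_i-a(t)\prec k^{-1/3}\sigma$ by Lemma \ref{modulus}. Therefore, w.o.p.,
\[
\textstyle\sum_iU_i\le ka(t)+k^{3/4}\sigma .
\]
Consider the paths from $(s,y)$ to $(s+kt,y')$ that avoid the atoms of $X$ and are within $R_j$ of $X$ at the $k+1$ given times. By \eqref{mass} and $M\le K^{-1/3}\sigma$, w.o.p.\ their total weight is at most
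\[
\exp\bigl\{ka(t)+2k^{3/4}\sigma-(y-y')^2/2kt\bigr\}\qquad\text{for all }y,y'.
\]
On the other hand, $a$ is superadditive by Jensen's inequality, so Lemma \ref{nondeg} gives $a(kt)\ge ka(t)+\frac12k^{9/10}\sigma$. By Lemma \ref{basic}(a) and $\sigma(kt)\le\sqrt k\,\sigma$, w.o.p.
\[
Z(s,y;s+kt,y')\ge\exp\bigl\{ka(t)+\tfrac13k^{9/10}\sigma-(y-y')^2/2kt\bigr\}\qquad\text{for }|y|,|y'|\le n^C .
\]
Condition on $X'_s=y$ and $X'_{s+kt}=y'$, and take the ratio.
\end{proof}

Consider the pinned pair with $\ell(N)/k\le d\le2\ell(N)$. For $z=(t,x)$ let $\Q^z=Q_F^z\otimes Q_G^z$. The {\sl blocks of level $j$} are the intervals $(cT_j,(c+1)T_j]$ with $c\in\bZ_+$. Call $z$ a {\sl fork} if $\rho_F(z),\rho_G(z)\ge e^{-W}$ and the following holds for every $1\le j<J$. If $t$ lies in a block of level $j$ with index $c\ge2$, then
\be\label{fork}
\Q^z(|X_r-X'_r|>R_j)\ge e^{-W}\quad\text{for some multiple $r$ of $T_{j-1}$ in }[(c-1)T_j,cT_j].
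\ee

{\sl Points that are not forks contribute negligibly to $\E\Phi_t$.} If one of the densities is below $e^{-W}$, this follows from \eqref{kappa}. Next, exchanging the two paths after their first shared atom preserves $\Q^z$. So \eqref{phi} can be written as
\[
\phi'_t(x)=E^{\Q^z}\bigl[X'_{t-1}-X_{t-1};\ \text{no shared atom before time }t\bigr].
\]
If \eqref{fork} fails, the probability of sharing no atom is at most $(k+1)e^{-W}$ plus the quenched probability of the event in Lemma \ref{tube}. By the Cauchy--Schwarz inequality, $\E[\phi_t'(x);\ \eqref{fork}\text{ fails}]$ is negligible, uniformly in $|x|\le n^C$. This proves the claim.

For $1\le i<K$ let $I_i=((i-1)\tau,(i+1)\tau)$. Let $B_i$ be the event that the forks have positive Lebesgue measure in some layer of $I_i$. Fix a constant $D$ and define
\[
\mathcal I=\{i:\ \E_{I_i}\ind_{B_i}\ge n^{-D}\}.
\]
Whether $i\in\mathcal I$ is decided by the layers outside $I_i$.

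\begin{lemma}\label{count}
$\E|\mathcal I|\le C_Jk^{31}$ for large $n$.
\end{lemma}

\begin{proof}
The idea is that many forks give many nearly optimal paths in independent directions, and shear invariance makes this unlikely. Let $m=3J$, and let $f(h)$ and $g(h)$ be the left side of \eqref{shear} for $F$ and for $G$.

{\sl Step 1: a volume bound.} Fix $0<r_1<\dots<r_m<N$. Let $\mathcal V$ be the space of functions $h$ that vanish at $0$ and $N$ and are linear except at the $r_l$. It is an $m$-dimensional Euclidean space under $\la\cdot,\cdot\ra$. Let $\mathcal B$ be its ball of radius $6\sqrt W$. Define the convex set
\[
\mathcal C=\{y\in\mathcal V:\ f(h)+g(h)\ge\la h,y\ra-14W\text{ for all }h\in\mathcal B\}.
\]
For $y\in\mathcal V$ let $h^y$ be the minimizer on $\mathcal V$ of the strongly convex function
\[
f(h)+g(h)+\tfrac12\|h\|^2-\la h,y\ra=(F+G)(\eta^h)+\tfrac32\|h-y/3\|^2+\text{const}.
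\]
If $y\in\mathcal C$, this function vanishes at $0$ and is positive on $\partial\mathcal B$, so $h^y\in\mathcal B$. By shear invariance $h^y$ has the law of $h^0+y/3$. Hence
\be\label{volume}
\E\operatorname{vol}\mathcal C\le\int_{\mathcal V}\P(h^0+y/3\in\mathcal B)\,dy=3^m\operatorname{vol}\mathcal B=C_mW^{m/2}.
\ee
For $31\le j<J$ we have $R_j^2/(WT_{j+1})=k^{(j-1)\theta-4}\ge k^6$. There are at most $K(k^2+1)^m$ ways to choose the $r_l$ as multiples of $T_{j-1}$ in one block of level $j+1$. By Markov's inequality, outside an event of probability $C_JK^{3/2}k^{-m}\le1/K$,
\be\label{small}
\operatorname{vol}\mathcal C<m^{-m}K^{-1/2}(R_j^2/T_{j+1})^{m/2}\qquad\text{for all such $j$ and $r_1,\dots,r_m$.}
\ee

{\sl Step 2: witnesses.} Let $\Omega_i$ be the event that $|F(\eta^h)-\E_{I_i}F(\eta^h)|\le W$, and likewise for $G$, for all $h$ in all the balls $\mathcal B$. For fixed $h$ this difference is $\prec K^{-\e}W$ by Lemma \ref{basic}(d). There are polynomially many balls, and on each of them the difference has a tame Lipschitz constant by convexity. A net argument shows that $\Omega_i$ holds w.o.p. So w.o.p., for all $i$, $\Omega_i$ holds and $\E_{I_i}\ind_{\Omega_i^c}<n^{-D}$. Assume this and \eqref{small}.

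For each $i\in\mathcal I$ we can then choose an environment $\eta'\in B_i\cap\Omega_i$ that agrees with $\eta$ outside $I_i$, and a fork $z$ of $\eta'$ with time in $I_i$. Call $z$ the {\sl witness} of $i$. Let $Y$ and $Y'$ be the mean paths under $Q_F^z$ and $Q_G^z$ in $\eta'$, each conditioned on some event of probability at least $e^{-W}/4$. Apply \eqref{shear} and Jensen's inequality in $\eta'$, at a cost $3W$. Then return to $\eta$ by means of $\Omega_i$, at a cost $4W$. This gives
\be\label{near}
f(h)\ge\la h,Y\ra-7W,\qquad g(h)\ge\la h,Y'\ra-7W\qquad\text{on every ball }\mathcal B .
\ee

Suppose that \eqref{fork} holds at $r$, say with $\Q^z(X_r'-X_r>R_j)\ge e^{-W}/2$. Let $y$ be the $e^{-W}/4$ quantile of $X_r$. The events $\{X_r\le y\}$ and $\{X_r'>y+R_j\}$ both have probability at least $e^{-W}/4$. Conditioning on them gives $|Y_r'-Y_r|\ge R_j$. By the Markov property, $Y=Y'$ from the time of $z$ onwards.

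{\sl Step 3: counting.} Let $31\le j<J$. We claim that within a block of level $j+1$, at most $2m$ blocks of level $j$ contain the time of a witness. Otherwise there are witnesses at times $t_0<\dots<t_m$ in pairwise nonadjacent blocks. Condition \eqref{fork} provides times $r_l$ with
\[
t_0\le r_1<t_1\le r_2<\dots\le r_m<t_m .
\]
Step 2 provides pairs $Y^l,Y'^l$ that satisfy \eqref{near}, where for $l=0$ we do not condition. Let $\Pi$ be the projection onto $\mathcal V$ defined by $\la\cdot,\cdot\ra$. For $l\ge1$, both $\Pi(Y^0+Y'^l)$ and $\Pi(Y^l+Y'^0)$ lie in $\mathcal C$. Their difference agrees with $Y'^l-Y^l$ at the times $r_1,\dots,r_m$. So it has size at least $R_j$ at $r_l$ and vanishes at $r_{l+1},\dots,r_m$.

The convex set $\mathcal C$ contains the Minkowski average of these $m$ segments. In the coordinates $(h_{r_1},\dots,h_{r_m})$ this is a parallelepiped of volume at least $(R_j/m)^m$. The Euclidean volume of $\mathcal V$ has density $(\det\Gamma)^{-1/2}$ in these coordinates, where $\Gamma$ is the covariance of a Brownian bridge on $[0,N]$ at the times $r_l$. Since $\det\Gamma\le NT_{j+1}^{m-1}\le KT_{j+1}^m$, we contradict \eqref{small}. The claim follows.

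Hence at most $(2m)^J$ blocks of level $31$ contain the time of a witness, and $|\mathcal I|\le(2m)^J(k^{31}+2)$. On the exceptional events use $|\mathcal I|\le K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Let $\mathsf v(d)=\E(A(0,d;N,0)-A_N)^2$. By stationarity,
\[
\mathsf v(d-x)=\E\bigl(A(0,d;N,0)-A(0,x;N,0)\bigr)^2 .
\]
The derivative of $A(0,x;N,0)$ at $x=0$ is $E^{Q_F}X_1=\la h,\bar X_F\ra$, where $h_0=0$ and $h_t=1-t/N$ for $t\ge1$. So Lemma \ref{cov} gives
\[
\mathsf v'(d)=2\sum_t(1-t/N)\,\E\Phi_t\le2\sum_{t\le\tau}\E\Phi_t+2\sum_{i=1}^{K-1}\sum_th^i_t\,\E\Phi_t,\qquad h^i_t=(1-|t/\tau-i|)_+ .
\]
Let $\ell(N)/k\le d\le2\ell(N)$. Then $d^2/\tau\ge k\sigma(N)$, so the sum over $t\le\tau$ is negligible by Lemma \ref{basic}(b) and \eqref{kappa}.

On the event $\{i\notin\mathcal I\}$, the mean of $\sum_th_t^i\Phi_t$ is at most $n^{C-D/2}$. Indeed, the part from $B_i^c$ is negligible, $\P(B_i,\,i\notin\mathcal I)\le n^{-D}$, and $\Phi_t$ is tame. Choose $D$ so that these terms add up to less than $\tau^{-1/2}$. On the event $\{i\in\mathcal I\}$ use Lemma \ref{cov} again:
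\[
\sum_th_t^i\,\E_{I_i}\Phi_t=\E_{I_i}\bigl[(G-\E_{I_i}G)\la h^i,\bar X_F\ra\bigr].
\]
By Lemma \ref{basic}(d), $G-\E_{I_i}G\prec W$. By the same lemma, the left side of \eqref{shear} is $\prec W$ at $\pm\sqrt{W\tau}\,h^i$. Jensen's inequality then gives $\la h^i,\bar X_F\ra\prec\sqrt{W/\tau}$. With Lemma \ref{count} we conclude that
\[
\mathsf v'(d)\le n^{o(1)}k^{31}W^{3/2}\tau^{-1/2}.
\]
Integrate over the range of $d$. Lemma \ref{modulus} gives $\mathsf v(\ell(N)/k)\prec k^{-2/3}\sigma(N)^2$, and Lemma \ref{nondeg} gives $\mathsf v(2\ell(N))\ge k^{-1/5}\sigma(N)^2$. Hence
\[
\sigma(N)^2\le k^{32}W^{3/2}\tau^{-1/2}\ell(N),\qquad\text{that is,}\qquad K^{(3\theta-1)/2}\le k^{32}.
\]
This contradicts \eqref{J}.
\end{proof}

\subsection{Upper bounds}\label{s-up}

We return to \eqref{H1}--\eqref{H2}. A superscript $M$, as in $Z^M$ or $\R^M$, means that the atoms of weight greater than $M$ are deleted. Define
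\[
t_*=n^{2\alpha(\mu\wedge6)/3},\qquad S(t)=(t/t_*)^{3/(2(\mu\wedge5)-1)} .
\]
Then $S(n)=n^\chi$. For polynomial $t\ge t_*$ and for $r\ge1$, \eqref{H1} gives
\be\label{number}
t\sqrt{tS(t)}\;\lambda(r,\infty)\le(nr)^{o(1)}S(t)^{\mu\wedge5}\,r^{-\mu},
\ee
with equality if $\mu\le6$.

\begin{lemma}\label{start}
$\R^1(t_*,1)$ holds. Moreover, let $\alpha,c,\e>0$. Then w.o.p., for all $t\le n^{-c}t_*$ and $|x|,|y|\le n^C$,
\[
n^{-\e}\le Z^1(0,x;t,y)/\E Z^1(0,x;t,y)\le n^\e .
\]
\end{lemma}

\begin{proof}
The case $\alpha=0$ is trivial, so let $\alpha>0$. For $L\le1$ put $\mathcal W(t,y)=Z^L(0,0;t,y)/\E Z^L(0,0;t,y)$ and $m_p=\int_0^Lu^p\,\lambda(dw)$. By \eqref{H2}, $m_p\le C_pL^{p-2}n^{-2\alpha}$ for $p\ge2$. Let $\tilde\xi_s=(1+m_1)^{-1}\xi_s^L-dx$. Duhamel's formula reads
\[
\mathcal W(t,y)=1+\sum_{s=1}^{t-1}\int\rho_0(s,x)\,\mathcal W(s,x)\,\tilde\xi_s(dx),
\]
where $\rho_0$ is the density of the Gaussian bridge. We have $\sum_s\int\rho_0^p\,dx\le C\sqrt t\le Cn^{2\alpha-c/2}$. So \eqref{kunita} gives
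\[
\|\mathcal W(t,y)-1\|_p\le C_p\bigl(n^{-c/4}+L^{1-2/p}n^{-c/2p}\bigr)\max_{s<t}\|\mathcal W(s,0)\|_p .
\]
By induction $\|\mathcal W\|_p\le2$. With $L=1$ this proves the upper bound at a fixed point. With $L=n^{-\alpha/4}$ it proves that $\mathcal W\ge\frac12$ w.o.p. The means of the two truncations have ratio $1+o(1)$, because $t_*\lambda(n^{-\alpha/4},\infty)\to0$. This proves the lower bound at a fixed point. Uniformity follows from \eqref{grid}. Thus $\R^1(n^{-c}t_*,1)$ holds for all small $c>0$, and Lemma \ref{basic}(e) gives $\R^1(t_*,1)$.
\end{proof}

Next we add heavy atoms. Assume $\R^M(t,S)$, and let $\ell=\sqrt{tS}$ and $M\le M'\le\infty$. Consider the atoms in the layers $1,\dots,t$ with weight in $(M,M']$. Let $\mathcal M(R)$ be the total weight of those with $|x|\le R$, and let $R_0$ be the smallest $|x|$ among them. Put
\[
H=\sup_{R\ge\ell}\frac{\ell\,\mathcal M(R)}{RS}.
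\]

\begin{lemma}\label{add}
For the polymer of length at most $t+1$ from the origin to $0$ or to the line, there is $\Lambda\prec S$ such that
\[
1\le Z^{M'}/Z^M\le1+2\exp\bigl\{\Lambda+CS(1+H^2)-R_0^2/24t\bigr\}.
\]
If $t\ell\int_M^{M'}(w/S)^j\lambda(dw)\le n^{o(1)}$ for $j=1,\dots,p$, where $p\ge2$, then $\|H\|_p\le n^{o(1)}$.
\end{lemma}

\begin{proof}
Order these atoms $z_1,z_2,\dots$ by $|x|$. Expand $Z^{M'}/Z^M$ according to the set of them that the path uses. By \eqref{rho1}, the joint density of a set is at most the density $\rho^M$ of its outermost point. With Lemma \ref{basic}(b) this gives
\[
\frac{Z^{M'}}{Z^M}-1\le\sum_j\rho^M(z_j)\,u_j\prod_{i<j}(1+u_i)\le e^\Lambda\int_{R_0}^\infty e^{\mathcal M(R)}\,\frac R{6t}\,e^{-R^2/12t}\,dR .
\]
Now use $\mathcal M(R)\le HS(1+R/\ell)\le CS(1+H^2)+R^2/24t$. For the last claim, $\mathcal M(R)/R$ is a reverse martingale, so $\|H\|_p\le2\|\mathcal M(\ell)/S\|_p$. The quantities in the hypothesis are half the cumulants of $\mathcal M(\ell)/S$.
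\end{proof}

\begin{proposition}\label{trunc}
$\R^M(t,M\vee S(t))$ holds for all polynomial $M\ge1$ and $t\ge t_*$.
\end{proposition}

\begin{proof}
By increasing $t$ we may assume that $M\le S(t)$. Replace $\lambda$ by its restriction to $(0,M]$. This preserves the upper bounds in \eqref{H1}--\eqref{H2}, which are all that we use.

Fix an integer $J$. Let $k=(t/t_*)^{1/J}$, $t_j=k^jt_*$ and $M_j=k^2S(t_j)$. We prove $\R^{M_j}(t_j,M_j)$ by induction. For $j=0$ it follows from Lemmas \ref{start} and \ref{add} and from \eqref{number}. Given the claim for $j$, Proposition \ref{core} yields $\R^{M_j}(t_{j+1},M_{j+1})$, because $k^{1/3}M_j\le M_{j+1}$. By \eqref{number},
\[
t_{j+1}\sqrt{t_{j+1}M_{j+1}}\int_{M_j}^{M_{j+1}}\frac w{M_{j+1}}\,\lambda(dw)\le n^{o(1)}k^{3/2}k^{1-2\mu}\le n^{o(1)}.
\]
Higher powers of $w/M_{j+1}$ give less. So $H\prec1$ in Lemma \ref{add}, and the claim for $j+1$ follows. Finally $M_J=k^2S(t)$, and $J$ is arbitrary.
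\end{proof}

From now on $S=S(n)=n^\chi$ and $\ell=\sqrt{nS}=n^\zeta$.

\begin{proof}[Proof of the upper bounds in Theorem \ref{main}]
Apply Lemma \ref{add} with $t=n$, $M=S$ and $M'=\infty$. Since $\mu>2$, \eqref{number} verifies its hypothesis with $p=2$. So $Z_n$ is finite and
\be\label{untrunc}
\E\log(Z_n/Z_n^S)\le n^{o(1)}S .
\ee
Proposition \ref{trunc} and Lemma \ref{basic}(a) now give the bound for $F=\log Z_n$. Choose $h$ with $\la h,X\ra=X_{\gamma n}$, and let $v=\sqrt{S/n}$. By \eqref{shear} and Jensen's inequality,
\[
vE^{Q_n}|X_{\gamma n}|\le\log2+|F(\eta^{vh})-F(\eta)|+|F(\eta^{-vh})-F(\eta)|+S/2 .
\]
Taking expectations gives the bound for the path.
\end{proof}

\subsection{Lower bounds}

The lower bounds of Theorem \ref{main} follow from the next statement.

\begin{proposition}\label{lower}
For every $\e>0$ and large $n$,
\[
\inf_c\P\bigl(|\log Z_n-c|>n^{\chi-\e}\bigr)\ge n^{-\e},\qquad\E Q_n\bigl(|X_{\gamma n}|>n^{\zeta-\e}\bigr)\ge n^{-\e}.
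\]
\end{proposition}

\begin{proof}[Proof for $\mu\le5$]
Let $U$ be the set of $(t,x,w)$ with $n/3\le t\le2n/3$, $\ell\le x\le2\ell$ and $w>n^\e S$. By \eqref{number} its intensity is $|U|=n^{-\mu\e+o(1)}$. Choose an atom $(z,w)$ from the normalized intensity on $U$, independently of $\eta$, and let $\eta^+$ be $\eta$ with this atom added. For any functional $0\le f\le1$, restriction to $\{\eta(U)=1\}$ gives
\be\label{plant}
\E f(\eta)\ge|U|\bigl(\E f(\eta^+)-|U|\bigr).
\ee
We have $\rho\ge\rho^SZ_n^S/Z_n$. By Lemma \ref{basic}(c), \eqref{untrunc} and the upper bound, with probability $1-o(1)$ both $-\log\rho(z)$ and $|\log Z_n-\E\log Z_n|$ are at most $n^{\e/2}S$. On this event the new atom raises $\log Z_n$ by at least $n^\e S/2$, and the new polymer measure is at least $(1-o(1))Q^z$.

By shear and reflection, the law of $X_{\gamma n}$ under $\E Q^z$ is symmetric about its mean in the absence of atoms. This mean is at least $c_\gamma\ell$. Both claims now follow from \eqref{plant}, since $\e$ is arbitrary.
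\end{proof}

For the rest of this section $\mu>5$. Put $\ell_*=\sqrt{t_*}$, so that
\[
n=t_*S^3,\qquad\ell=\ell_*S^2,\qquad S\ell/n=1/\ell_* .
\]
Fix $\delta>0$ small in terms of $\mu$ and $\alpha$, and then $\e>0$ much smaller than $\delta$. Constants $C$ in exponents may depend on $\mu$. Until the last paragraph of this section we delete all atoms of weight greater than $M=n^{-\delta}S$. Reverse time, so that our polymer is $F$ in the pinned or free pair of Section \ref{s-cov}, with $N=n$ and $d=n^\e\ell$.

\begin{lemma}\label{force}
The sum $\Phi=\sum_t\E\Phi_t$ is at least $n^{-C\e}/\ell_*$.
\end{lemma}

\begin{proof}
Sample $(X,X')$ from $\Q=Q_F\otimes Q_G$ and interpolate both paths by independent Brownian bridges. They meet for the first time at some $\mathsf T\le n$. Apart from events of probability $o(1)$, we shall bound the probability of this meeting by $n^{C\e}\ell_*\Phi$.

{\sl Step 1: the meeting time.} Exchanging the paths at $\mathsf T$, as in \cite{KM}, shows that the law of $(X_s,X_s')$ on $\{\mathsf T\le s\}$ is symmetric. Its full law has density $\rho_F(s,x)\rho_G(s,y)$, and exchanging $x$ and $y$ multiplies this by $e^{\phi_s(x)-\phi_s(y)}$. Hence, for integer $s$ and an event $\mathcal E$ that depends on $(X_s,X_s')$,
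\be\label{KM}
\Q(\mathsf T>s,\ \mathcal E)\le E^\Q\bigl[(\phi_s(X_s')-\phi_s(X_s))_+\ind_{\mathcal E}\bigr]+2\Q(X_0>X_0').
\ee
By Lemma \ref{basic}(b) the last term has negligible mean, and $\mathsf T>n/2$ w.o.p. At time $s=n-t_*M$ both paths are w.o.p.\ within $n^\e\ell_*\sqrt{SM}$ of $0$. Since $\E\phi_s'\le2d/n$, \eqref{KM} shows that $\mathsf T>s$ has probability $O(n^{2\e-\delta/2})$. So we may assume that
\[
n/2<\mathsf T\le n-t_*M .
\]

{\sl Step 2: the paths near the meeting.} Call a path {\sl regular} if it stays in $[-2d,2d]$ and has the following property for every $r\in\{1,2,4,\dots\}$. On each integer interval of length $b\le50t_*r$ inside which it uses no atom of weight above $r$, it stays within $n^\e\sqrt{rb}$ of its chord.

Both paths are regular w.o.p. Indeed, given the positions at the ends of the interval, the probability of a violation is at most the probability of such a deviation for the polymer truncated at $r$. Proposition \ref{trunc} gives $\R^r(50t_*r,r)$. Apply Lemma \ref{basic}(a) to both environments in \eqref{shear} and use Chernoff's bound. The estimate is uniform in the endpoints.

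Let $t=\lceil\mathsf T\rceil-1$, $x=X_{\mathsf T}$ and $V=n^{3\e}$. Define boxes
\[
B_r=[t-20t_*r,\,t+20t_*r]\times[x-V\ell_*r,\,x+V\ell_*r].
\]
Let $r_0\ge1$ be the least power of $2$ such that $B_r$ contains no atom of weight above $r$ for any dyadic $r\ge r_0$. By \eqref{number} and $\mu>5$, with probability $1-o(1)$ there is no atom of weight above $M/2V^4$ in $[0,n]\times[-3d,3d]$. So we may assume that $r_0\le M/V^4$.

Take any regular path that comes within $n^{2\e}$ of $x$ during $[t,t+1]$. We claim that for dyadic $r\ge r_0$ it stays within $2n^{2\e}\ell_*r$ of $x$ throughout the time interval of $B_r$, intersected with $[0,n]$. We argue by downward induction, starting from $r\asymp n$, where the chord has slope at most $2d/n\le1/\ell_*$. If the path uses no atom above $r$ on the interval of $B_r$, then by regularity the slope of its chord changes by at most $Cn^\e/\ell_*$ when $r$ is halved. So the slopes stay below $Cn^\e\log n/\ell_*$, and the claim holds for $r$. In turn the path lies in $B_{r/2}$ on the next interval. If $r/2\ge r_0$, it therefore uses no atom above $r/2$ there, and the induction continues.

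{\sl Step 3: the event $r_0=r$.} Fix a dyadic $r\le M/V^4$. Divide the possible range of $(t,x)$ into cells $c=[t_c,t_c+t_*r)\times[x_c,x_c+\ell_*r)$, and let $J_c=[x_c-V\ell_*r,x_c+V\ell_*r]$. Let $\mathcal E_c$ be the set of paths that, at the times within $15t_*r$ of $t_c$, stay in $J_c$ and use no atom above $r$. If $r_0=r$ and $(t,x)\in c$, then $X,X'\in\mathcal E_c$. If also $r>1$, then by minimality of $r_0$ there is an atom in
\[
U_c=[t_c-10t_*r,\,t_c+11t_*r]\times J_c\times(r/2,r].
\]

Let $s\in[t_c-13t_*r,\,t_c-12t_*r)$ and $y\in J_c$. Condition $Q_F$ on its positions at times $t_c\pm15t_*r$, and suppose they lie in $J_c$. Let $Z$ be the partition function between them. The conditional probability of $\mathcal E_c$ is at most $Z^r/Z$. The conditional density at $(s,y)$ is at least $\rho^r(s,y)Z^r/Z$. By Lemma \ref{basic}(c), $\rho^r(s,y)\ge e^{-V^3r}$ w.o.p. Hence, w.o.p.,
\[
\rho_F(s,y)\ge e^{-V^3r}Q_F(\mathcal E_c)\qquad\text{for all }y\in J_c,
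\]
and the same holds for $G$. Put
\[
m_{c,s}(R)=\int_{J_c}\ind\{(\rho_F\wedge\rho_G)(s,y)\ge e^{-R}\}\,\phi_s'(y)\,dy .
\]
Either $Q_F(\mathcal E_c)\wedge Q_G(\mathcal E_c)\le e^{-V}$, or the indicator with $R=2V^3r$ equals $1$ on all of $J_c$. So by \eqref{KM}, up to a term of negligible mean,
\[
\Q(\mathsf T>t_c;\ X,X'\in\mathcal E_c)\le m_{c,s}(2V^3r).
\]
Adding an atom of $U_c$ does not change $\phi'_s$, and it multiplies the densities by at most $e^r$. By Mecke's formula,
\[
\E\bigl[\eta(U_c)\,m_{c,s}(2V^3r)\bigr]\le|U_c|\,\E m_{c,s}(3V^3r),\qquad|U_c|\le n^{C\e}t_*\ell_*n^{-\alpha\mu}r^{2-\mu}.
\]

If $a\wedge b\ge e^{-R}$ and $R\ge1$, integration over $e^R\le v\le e^{2R}$ gives $\kappa(a,b)\ge\frac14R\,\lambda(3R,M]$. For $R=3V^3r$ this is at least $n^{-C\e}n^{-\alpha\mu}r^{1-\mu}$, by \eqref{H1}. Average over the $t_*r$ values of $s$ and sum over the cells. Each point $(s,y)$ is counted $O(V)$ times, so
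\[
\sum_c\frac1{t_*r}\sum_s\E m_{c,s}(3V^3r)\le n^{C\e}\,t_*^{-1}n^{\alpha\mu}r^{\mu-2}\,\Phi .
\]
For $r>1$ we multiply by $|U_c|$. So the event $r_0=r$ has probability at most $n^{C\e}\ell_*\Phi$, up to a negligible term. If $\mu\le6$ or $\alpha=0$, then $n^{\alpha\mu}=t_*\ell_*$, and the same bound holds for $r=1$. There are $O(\log n)$ values of $r$, so the lemma is proved in these cases.

{\sl Step 4: the event $r_0=1$ when $\mu>6$ and $\alpha>0$.} Continue the induction of Step 2 with $r=1$ through intervals of length $b\le t_*$. It shows that the paths considered there move by at most $n^{2\e}\sqrt b$ within time $b$ of $t$. Now fix $b=\sqrt{t_*}$. Call $y$ {\sl good} for $F$ at time $t$ if, given $X_t=y$, the following has $Q_F$-probability at least $\frac12$: the path uses no atom above $1$ in $(t-b,t+b)$, and $|X_{t\pm b}-y|\le V\sqrt b$.

W.o.p., for every $t$ the path is regular with conditional probability at least $\frac12$ given $X_t$. So on $\{r_0=1\}$ we may assume that $X_t$ is good for $F$, that $X_t'$ is good for $G$, and that $|X_t-X_t'|\le V$.

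Let $y$ be good and $|y'-y|\le V$. Decompose $\rho_F(t,y)$ according to the positions at times $t\pm b$. At least half of it comes from the paths just described. For these, moving $y$ to $y'$ changes the Gaussian factors by $1+o(1)$, since $V^2\ll\sqrt b$. By Lemma \ref{start}, w.o.p.
\[
\rho_F(t,y')\ge n^{-\e}\rho_F(t,y).
\]
Good points carry no atom above $1$. Hence $Q_F(X_t\text{ is good},\,|X_t-y'|\le V)\le n^{C\e}\rho_F(t,y')$ w.o.p., and likewise for $G$. By \eqref{KM}, the probability of $r_0=1$ is at most
\[
n^{C\e}\sum_t\E\int\rho_F\rho_G\,\phi_t'\,dy'+o(1).
\]
Finally, \eqref{H2} and \eqref{rho1} give $\kappa(\rho_F,\rho_G)\ge cn^{-2\alpha}\rho_F\rho_G=c\rho_F\rho_G/\ell_*$. So this probability is also at most $n^{C\e}\ell_*\Phi+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower} for $\mu>5$]
We first show that $\Phi$ does not come from the two ends of the time interval. The times $t\le n/2$ contribute negligibly, by Lemma \ref{basic}(b) and \eqref{kappa}.

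Let $n'=t_*M^3=n^{1-3\delta}$, and let $I$ be the last $2n'$ layers. Let $h$ vanish until time $n-2n'$, rise linearly to $1$ at time $n-n'$, and stay there until $n-1$, with $h_n=0$. Put $Y=\bar X_G-\bar X_F$. By Lemma \ref{cov},
\[
\sum_{t\ge n-n'}\E\Phi_t\le-\E\bigl[(G-\E_IG)\la h,Y\ra\bigr].
\]
Since $\phi_t$ is nondecreasing, $Y_t\ge0$. Also $\E Y_t=d(1-t/n)$, so $\E|\la h,Y\ra|\le4d/n$. By Proposition \ref{trunc} and Lemma \ref{basic}(d), $G-\E_IG\prec M$. The sum is therefore at most $n^{2\e-\delta}/\ell_*$. By Lemma \ref{force}, the times in $[n/2,n-n']$ contribute at least $n^{-C\e}/\ell_*$ to $\Phi$.

Let $s=(1-\gamma)n$. Take $h_t=(t\wedge s)(n-t\vee s)/n$ for the pinned pair and $h_t=n-t\vee s$ for the free pair. Then $\la h,X\ra=X_s$ under $Q_F$. Also $h\ge0$, and $h\ge c_\gamma n'$ on $[n/2,n-n']$. Lemma \ref{cov} gives
\[
\E\bigl[(G-\E G)\,E^{Q_F}X_s\bigr]\ge n^{1-4\delta}/\ell_*=n^{-4\delta}S\ell .
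\]
We know that $G-\E G\prec S$, and that $X_s\prec\ell$ under $\E Q_F$. Moreover $G-\E G$ has the law of $F-\E F$. Consequently each of the three events
\[
F-\E F\ge n^{-6\delta}S,\qquad F-\E F\le-n^{-6\delta}S,\qquad|X_s|\ge n^{-6\delta}\ell
\]
has annealed probability at least $n^{-6\delta}$.

It remains to restore the atoms above $M$. Let $c=\chi(\mu-5)/4$, and apply Lemma \ref{add} with $t=n$ and $M'=\infty$. For small $\delta$, \eqref{number} gives $\P(R_0\le n^{2c}\ell)\le n^{-c}$ and $\P(H>n^c)\le n^{-c}$. So with probability at least $1-3n^{-c}$ we have $Z_n^M\le Z_n\le2Z_n^M$, and hence $Q_n\ge\frac12Q_n^M$. Since $\delta$ can be arbitrarily small compared with $c$, the proposition follows.
\end{proof}

\section{Proofs for the lattice polymer}\label{pf-lat}

\begin{proof}[Proof of Theorem \ref{main2}]
Since $\mu<6$, we have $\alpha_c=3/(2\mu)>\frac14$. Choose $\delta\in(0,\frac1{100})$ and $\alpha_\mu<\alpha_c$ such that for $\alpha>\alpha_\mu$
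\[
2\alpha-\tfrac12>20\delta\qquad\text{and}\qquad\tfrac32-\alpha\mu<\tfrac12\delta .
\]
Call a site $(t,x)$ with $t+x$ even {\sl heavy} if $\beta\omega(t,x)>1$. Let $\lambda$ be one half of the law of $\log(2e^{\beta\omega}-1)$ on the event $\{\beta\omega>1\}$. It satisfies \eqref{H1}--\eqref{H2}, so Section \ref{pf-poi} applies to the point-to-line polymer $(Z_n,Q_n)$ with this intensity. Let $m=\E[e^{\beta\omega}\mid\beta\omega\le1]=1+O(\beta)$.

We construct a coupling such that, for any given $y$, with probability $1-O(n^{-\delta/2})$,
\be\label{couple}
m^{-n}\mathcal Z_n=(1+O(n^{-\delta}))Z_n,\qquad\mathcal Q_n(|\mathsf S_n|>y)=Q_n(|X_n|>y)+O(n^{-\delta}).
\ee
The theorem then follows from the upper bounds in Theorem \ref{main} and from Proposition \ref{lower}.

Condition on the heavy sites and their weights. Write $e^{\beta\omega}/m=\vartheta+u$. At a heavy site take $\vartheta=1$, so that $u=(1+O(\beta))(e^{\beta\omega}-1)$. At any other site take $u=0$. The variables $\vartheta$ are independent, with mean $1$ and variance at most $C\beta^2$.

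{\sl Distant heavy sites.} Let $B=n^{1/2+\delta}$. The sum of $\beta\omega$ over the heavy sites in $[1,n]\times[-R,R]$ has mean at most $n^{\delta/2}R/\sqrt n$. By Markov's inequality, with probability $1-O(n^{-\delta/2})$, this sum is at most $4^jn^{2\delta}/4$ for $R=2^{j+1}B$ and all $j\ge0$. The walk reaches distance $2^jB$ with probability at most $2\exp(-4^jn^{2\delta}/2)$. A first moment bound now shows that setting $u=0$ for $|x|>B$ changes $m^{-n}\mathcal Z_n$ by at most $e^{-n^\delta}$ w.o.p. The same argument removes the distant atoms from $Z_n\ge1$.

{\sl The remaining heavy sites.} Associate the cell $\{t\}\times[x-1,x+1)$ with the site $(t,x)$. The mean number of atoms in a cell is $q=\P(\beta\omega>1)$. Outside an event of probability $O(nBq^2)$, we can match the heavy sites with $|x|\le B$ to the atoms in their cells, so that weight $\omega$ corresponds to mass $2(e^{\beta\omega}-1)$. With probability $1-O(n^{-\delta/2})$ there are at most $n^{2\delta}$ such sites, and their times are at least $n^{1-5\delta}$ away from each other and from $0$ and $n$.

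Expand both partition functions according to the set of heavy sites, or atoms, whose factor $u$ is used. On the lattice, consecutive sites are joined by a partition function with weights $\vartheta$. For time difference $g$ and displacement $x$ its mean is $P(\mathsf S_g=x)$. By Stirling's formula this equals $2p_g(x')(1+O(n^{-3\delta}))$ whenever $|x'-x|\le2$.

The ratio of this partition function to its mean has variance at most $E[(1+C\beta^2)^L]-1$, where $L$ counts the intersections of two independent bridges. We have $Ee^{L/\sqrt n}\le C$. This is standard for walks, and either half of a bridge with $|x|\le g/2$ has a bounded density with respect to a biased walk. So the variance is at most $C\beta^2\sqrt n\le Cn^{-20\delta}$. By Chebyshev's inequality and a union bound over $O(n^{4\delta})$ pairs, all these ratios are $1+O(n^{-3\delta})$ with probability $1-O(n^{-10\delta})$.

The same variance bound holds for the last factor, which has a free end, with or without the restriction $|\mathsf S_n|>y$. By the Berry--Esseen theorem this factor is within $O(n^{-3\delta})$ of its Gaussian counterpart. Each term of the expansion has $O(n^{2\delta})$ factors, and the factors $2$ from the local limit theorem match those in the masses of the atoms. This proves \eqref{couple}.
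\end{proof}

\section{Facts about Poisson processes}\label{facts}

Let $\eta$ be a Poisson process with $\sigma$-finite intensity $\nu$. Mecke's formula \cite[Chapter 4]{LP} states that for nonnegative or integrable $f$,
\be\label{mecke}
\E\sum_{z\in\eta}f(z,\eta)=\int\E f(z,\eta+\delta_z)\,\nu(dz).
\ee
The same formula holds for sums over $k$-tuples of distinct points, with $\nu^{\otimes k}$ in place of $\nu$.

The Harris--FKG inequality \cite[Chapter 20]{LP} states that if $f$ is increasing, $g$ is decreasing and both are square integrable, then
\be\label{fkg}
\E[f(\eta)g(\eta)]\le\E f(\eta)\,\E g(\eta).
\ee

Finally, suppose that $f(z)$ depends only on the layers before that of $z$. Kunita's inequality \cite[Theorem 4.4.23]{App} gives, for $p\ge2$,
\be\label{kunita}
\E\Bigl|\int f\,d(\eta-\nu)\Bigr|^p\le C_p\,\E\Bigl[\Bigl(\int f^2\,d\nu\Bigr)^{p/2}+\int|f|^p\,d\nu\Bigr].
\ee
To put this in the usual continuous-time form, give each atom of layer $t$ an independent uniform time in $(t,t+1)$.

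\begin{thebibliography}{99}

\bibitem{AKQ} T. Alberts, K. Khanin and J. Quastel, Intermediate disorder regime for directed polymers in dimension $1+1$, \emph{Phys. Rev. Lett.} 105 (2010), 090603.

\bibitem{App} D. Applebaum, \emph{L\'evy Processes and Stochastic Calculus}, 2nd ed., Cambridge University Press, 2009.

\bibitem{AL} A. Auffinger and O. Louidor, Directed polymers in a random environment with heavy tails, \emph{Comm. Pure Appl. Math.} 64 (2011), 183--204.

\bibitem{BL} Y. Bakhtin and L. Li, Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation, \emph{Comm. Pure Appl. Math.} 72 (2019), 536--619.

\bibitem{BSV} J. Baslingker, D. Spivak and B. Vir\'ag, The shape function of last passage percolation up to constants, arXiv:2611.24319.

\bibitem{BHS} R. Basu, C. Hoffman and A. Sly, Nonexistence of bigeodesics in planar exponential last passage percolation, \emph{Comm. Math. Phys.} 389 (2022), 1--30.

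\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly, Last passage percolation with a defect line and the solution of the slow bond problem, arXiv:1408.3464.

\bibitem{BLa} Q. Berger and H. Lacoin, The continuum directed polymer in L\'evy noise, \emph{J. \'Ec. polytech. Math.} 9 (2022), 213--280.

\bibitem{BT} Q. Berger and N. Torri, Directed polymers in heavy-tail random environment, \emph{Ann. Probab.} 47 (2019), 4024--4076.

\bibitem{BBP} G. Biroli, J.-P. Bouchaud and M. Potters, Extreme value problems in random matrix theory and other disordered systems, \emph{J. Stat. Mech.} (2007), P07019.

\bibitem{DZ} P. S. Dey and N. Zygouras, High temperature limits for $(1+1)$-dimensional directed polymer with heavy-tailed disorder, \emph{Ann. Probab.} 44 (2016), 4006--4048.

\bibitem{GGN} S. Ganguly, V. Ginsburg and K. Nam, Last passage percolation in hierarchical environments, arXiv:2411.08018.

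\bibitem{GQ} Y. Gu and J. Quastel, Integration by parts and invariant measure for KPZ, arXiv:2409.08465.

\bibitem{GLBR} T. Gueudr\'e, P. Le Doussal, J.-P. Bouchaud and A. Rosso, Revisiting directed polymers with heavy-tailed disorder, arXiv:1411.1242.

\bibitem{HM} B. Hambly and J. B. Martin, Heavy tails in last-passage percolation, \emph{Probab. Theory Related Fields} 137 (2007), 227--275.

\bibitem{KM} S. Karlin and J. McGregor, Coincidence probabilities, \emph{Pacific J. Math.} 9 (1959), 1141--1164.

\bibitem{KQ} A. Krishnan and J. Quastel, Tracy--Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder, \emph{Ann. Appl. Probab.} 28 (2018), 3736--3764.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.

\bibitem{MSV} G. R. Moreno Flores, T. Sepp\"al\"ainen and B. Valk\'o, Fluctuation exponents for directed polymers in the intermediate disorder regime, arXiv:1312.0519.

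\bibitem{Ran} J. Ransford, Universality of directed polymers in the intermediate disorder regime, arXiv:2304.04871.

\end{thebibliography}

\end{document}
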